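# Optimal Model Selection for High-Dimensional Regression by Polynomial-Time Posterior Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A response depends linearly on about $s_0$ out of $p$ covariates, and we want to find these covariates from $n\le p$ noisy samples. Under a spike-and-slab prior, the best possible selector is a function of the posterior distribution. Earlier polynomial-time posterior samplers restrict the signal strength, or need $n$ proportional to $p$, or need $n$ polynomially larger than $s_0$.

We prove that an annealed Gibbs sampler draws from the posterior in polynomial time once $n\ge C(s_0+\log p)\log^3p$. The slab is arbitrary, the signal-to-noise ratio may be arbitrarily small or exponentially large, and the Gaussian design may have any well-conditioned covariance, provided $s_0\le p^{1-c}$. A similar result holds for deterministic designs under conditions that can be checked in polynomial time. Consequently, efficient selectors match every other selector up to an inverse polynomial error, with no irrepresentability or minimum-coefficient condition. The proof rests on a Poincaré inequality obtained by exchanging coordinates between two posterior samples.

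## 1 Introduction

We observe a design matrix $\mathbf X\in\mathbb R^{n\times p}$ and a response vector
$$Y=\mathbf X\theta_0+W,\qquad W\sim\mathsf N(0,\sigma^2 I_n),\tag{1}$$
where $\sigma>0$ and $\theta_0$ is sparse. Model selection is the problem of finding $S=\operatorname{supp}(\theta_0)$.

The Lasso finds $S$ under the irrepresentability condition, provided every nonzero coefficient exceeds a multiple of $\sigma\sqrt{(\log p)/n}$ [ZY06, MB06, Wai09]. Javanmard and Montanari [JM13] weakened irrepresentability by passing to the Gauss-Lasso. They also raised the underlying question: how well can any computationally practical method select a model? Later work dispensed with irrepresentability [Zha10, LW17, FZ19]. Like [JM13], it gives sufficient conditions for exact recovery. It does not say whether exhaustive computation does better near the detection threshold, or when exact recovery is impossible.

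This question has a precise form when the coefficients are random. Let the coordinates of $\theta_0$ be independent, with law $\nu=\nu_1\otimes\cdots\otimes\nu_p$, and put $q_i=\nu_i(\mathbb R\setminus\{0\})$. This is the spike-and-slab prior [MB88, GM93]. The law of a nonzero coefficient is called the slab. The posterior is $\mu_{Y,\sigma}$, where
$$\mu_{y,\sigma}(d\theta)\propto\exp\Big\{-\frac{\|y-\mathbf X\theta\|_2^2}{2\sigma^2}\Big\}\,\nu(d\theta).\tag{2}$$
Its most likely support maximizes the probability of exact recovery, and its inclusion probabilities determine the selector with the fewest expected errors. The difficulty is that (2) is a mixture over $2^p$ supports.

Write $s_0$ for the expected sparsity. Yang, Wainwright and Jordan [YWJ16] proved rapid mixing for a related posterior when the coefficients are either large or jointly negligible, so that one model dominates. Montanari and Wu [MW24] sample the posterior when $n/p$ exceeds a constant. Kumar, Sarkar, Tian and Zhu [KSTZ25] gave the first sampler for every signal-to-noise ratio with $n\ll p$. It applies to Gaussian slabs and nearly isometric random designs, and needs $n\ge s_0^3\operatorname{polylog}(p)$. The best subsequent exponent that we know of is $3/2$, for i.i.d. Gaussian designs [KSTZ26].

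We obtain the exponent $1$, for arbitrary slabs and correlated designs. The algorithm adds noise to the response and then removes it gradually while running the Gibbs sampler.

> **Annealed Gibbs sampler**
>
> **Input:** $Y,\mathbf X,\sigma,\nu$, and parameters $\gamma,K,T$.
>
> 1. Set $\sigma_t=\sigma(1+\gamma)^{(K-t)/2}$ and $Y^K=Y$. For $t=K,\dots,1$, set $Y^{t-1}=Y^t+\sqrt\gamma\,\sigma_t g^t$, with independent $g^t\sim\mathsf N(0,I_n)$.
> 2. Draw $\theta\sim\nu$.
> 3. For $t=1,\dots,K$, repeat $T$ times: choose $i\in[p]$ uniformly and redraw $\theta_i$ from its conditional law under $\mu_t\equiv\mu_{Y^t,\sigma_t}$.
>
> **Output:** $\theta$.

The conditional law in step 3 is proportional to
$$\exp\Big\{-\frac{\|x_i\|_2^2(u-z_i)^2}{2\sigma_t^2}\Big\}\nu_i(du),\qquad z_i=\theta_i+\frac{\langle x_i,Y^t-\mathbf X\theta\rangle}{\|x_i\|_2^2},\tag{3}$$
where $x_i$ is the $i$-th column of $\mathbf X$. Note that $z_i$ does not depend on $\theta_i$. We count one such one-dimensional draw as a step. It is explicit for Gaussian, Laplace and finitely supported slabs.

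To see why the algorithm works, take two independent posterior samples $\theta,\theta'$. Reveal the unordered pair $\{\theta_i,\theta_i'\}$ for each $i$. What remains unknown is one sign for each coordinate where the samples differ. These signs form an Ising model from which both the prior and the response have cancelled. Its interactions involve only the columns in $\operatorname{supp}(\theta)\cup\operatorname{supp}(\theta')$. We show that this model is usually at high temperature, apart from small blocks, and that its Poincaré inequality passes to the posterior.

Our contributions are as follows.

1. We introduce a *paired isometry condition* (PIC) and prove that it suffices for posterior sampling (Theorem 2.1). It follows from the restricted isometry property with constant $c/\log p$.
2. We verify PIC for deterministic designs under checkable assumptions (Theorem 2.4), and for correlated Gaussian designs with $n\ge C(s_0+\log p)\log^3p$ (Theorem 3.1).
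3. In these settings, polynomial-time selectors attain the optimal recovery probability and the optimal Hamming risk, up to $p^{-A}$ for any fixed $A$ (Theorem 3.2).
4. For a Cauchy slab we also treat fixed $\theta_0$. Sampling takes polynomial time when the restricted isometry constant is $c/\log p$, and is NP-hard when it is $C/\sqrt{\log p}$ (Section 2.3).

The algorithm is given $\nu$ and $\sigma$. We do not claim that the logarithmic factors are optimal. With strongly correlated columns, the exponent of the running time is a large constant.

Sections 2 and 3 state the results for deterministic and Gaussian designs. Sections 4 to 6 contain the proofs, with one lemma and the hardness reduction deferred to the appendices.

### 1.1 An example

We adapt the confounded design of [JM13]. Divide the covariates into independent triples of the form
$$\Big(Z_1,\ Z_2,\ \tfrac23Z_1+\tfrac23Z_2+\tfrac13Z_3\Big),$$
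with $Z_1,Z_2,Z_3$ independent standard normal. Let each coefficient be nonzero with probability $p^{-1/4}$, so that $s_0=p^{3/4}$. Take a centered Gaussian slab of variance $\sigma^2(\log p)/n$.

In order $\sqrt p$ triples, exactly the first two covariates are active and their signs agree. There the population irrepresentability quantity equals $4/3$, so the condition fails. A constant fraction of the coefficients lie below the detection threshold, so minimum-coefficient conditions fail too. A requirement $n\ge s_0^{3/2}$ would mean more samples than covariates.

The covariance has eigenvalues $1$ and $1\pm2\sqrt2/3$. Hence Theorems 3.1 and 3.2 apply with $n=Cp^{3/4}\log^3p$.

### 1.2 Further related work

Candès and Plan [CP09] analyze the Lasso for random supports and signs, under bounds on the coherence and operator norm of the design. Theorem 2.4 has assumptions of this kind, but permits large correlations and arbitrary coefficients. Graphlet screening [JZZ14] attains the optimal exponent of the Hamming risk for sparse Gram matrices. Chen, Li, Tian and Zhu [CLTZ26] obtain optimal $\ell_\infty$ error from $O(s_0\log p)$ samples. Gao and Aragam [GA25] study computational barriers under general dependence. These works do not sample the posterior.

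Several of our tools have earlier sources. Duplicating a spin system is classical in the theory of correlation inequalities [Leb74], and Caputo and Sinclair [CS24] study dynamics that exchange spins between two configurations. Lemma 4.1 is a block version of the argument of Bauerschmidt and Bodineau [BB19]; see also [EKZ22]. Weak Poincaré inequalities were combined with annealing in [HMRW25], and approximate spectral gaps were used for variable selection in [Atc21]. Annealing by adding noise to the observations appears in [XGP25]. The rounding argument in Section 5 is a form of Maurey's empirical method, as used in [RV08, HR16].

### 1.3 Notations

We write $\widehat\Sigma=\mathbf X^{\mathsf T}\mathbf X/n$. For a matrix $G$, $G_{U,U'}$ is a submatrix and $\|G\|_2$ is the operator norm. The vector $\theta_{-i}$ omits coordinate $i$. Total variation distance is $d_{\rm TV}$. The law of the sampler's output given $(\mathbf X,Y)$ is $\widehat\mu$.

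The design has the restricted isometry property $\mathrm{RIP}(s,\varepsilon)$ if $\|\widehat\Sigma_{U,U}-I\|_2\le\varepsilon$ whenever $|U|\le s$.

We often use the following Chernoff bound. If $Z$ is a sum of independent $[0,1]$-valued variables, then
$$\mathbb P\{Z\ge2\,\mathbb EZ+x\}\le e^{-x}.\tag{4}$$

## 2 Deterministic designs

We first give a general sufficient condition, then describe designs that satisfy it, and finally turn to fixed coefficient vectors. Except in Section 2.3, $\theta_0\sim\nu$.

### 2.1 The paired isometry condition

Let $m\ge1$ be an integer and $C_{\min}\in(0,1]$. Call $U\subseteq[p]$ *$(m,C_{\min},\varepsilon)$-regular* if there are a partition of $U$ into blocks of size at most $m$ and a symmetric matrix $D$, block diagonal for this partition, such that
$$D\succeq C_{\min}I,\qquad\|\widehat\Sigma_{U,U}-D\|_2\le\varepsilon .$$
Subsets of regular sets are regular.

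**Paired isometry condition.** The pair $(\widehat\Sigma,\nu)$ satisfies $\mathrm{PIC}(m,C_{\min},\varepsilon,\delta)$ if there is a family $\mathcal S$ of subsets of $[p]$ such that $\nu\{\operatorname{supp}(\theta)\in\mathcal S\}\ge1-\delta$ and $S\cup S'$ is $(m,C_{\min},\varepsilon)$-regular for all $S,S'\in\mathcal S$.

The condition involves neither the slab nor the noise level. It concerns all pairs in $\mathcal S$ because two posterior samples are dependent through $Y$.

**Theorem 2.1.** *Let $\delta\in(0,1/2)$ and $\widehat\Sigma_{ii}\le2$ for all $i$. Assume that*

*(i) $\mathrm{PIC}(m,C_{\min},\varepsilon,\delta)$ holds with $\varepsilon\le C_{\min}^2/(512\,m\log(2p/\delta))$;*

*(ii) $\nu\{\|\mathbf X\theta\|_2>\sigma e^L\}\le\delta$ for some $L\ge0$.*

*Set $M=\sqrt n+\sqrt{2\log(1/\delta)}$, $\Lambda=(2p/\delta)^{256m(m-1)/C_{\min}^2}$, and*
$$\gamma=(4M)^{-4},\qquad K=\big\lceil4\gamma^{-1}(L+\log(1/\delta))\big\rceil,\qquad T=\big\lceil4p\Lambda\log(1/\delta)\big\rceil.\tag{5}$$
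*Then*
$$\mathbb E\,d_{\rm TV}(\widehat\mu,\mu_{Y,\sigma})\le12K\sqrt\delta .$$

Theorem 2.1 is proved in Section 4. Assumption (ii) only determines the initial noise level. The signal-to-noise ratio enters through its logarithm $L$.

### 2.2 Designs that satisfy the condition

In this subsection and in Section 3 we assume
$$n\le p,\qquad\nu\{\|\theta\|_\infty>\sigma e^p\}\le e^{-\sqrt p}.\tag{6}$$
The second requirement allows exponentially large signal-to-noise ratios. We fix $A\ge1$ and say that the sampler *succeeds* if $\mathbb E\,d_{\rm TV}(\widehat\mu,\mu_{Y,\sigma})\le p^{-A}$. From here on, the results hold for $p$ sufficiently large in terms of the fixed constants.

**Corollary 2.2.** *There are $C,c>0$, depending only on $A$, such that the following holds. If $\sum_iq_i\le s_0$ and $\mathbf X$ satisfies $\mathrm{RIP}(C(s_0+\log p),\,c/\log p)$, then the sampler succeeds within $p^5$ steps.*

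Here $m=\Lambda=1$. If $L=O(\log p)$, the number of steps in (5) is $O(pn^2\log^2p)$.

PIC holds well beyond restricted isometry. For a symmetric matrix $G$, let $\Gamma(G)$ be the graph on $[p]$ that joins $i\ne j$ when $|G_{ij}|>(\log p)^{-5}$. Let $\Delta(G)$ be its maximum degree.

**Lemma 2.3.** *Fix $a,A'>0$ and put $m=\lceil2(A'+3)/a\rceil$. Let $G\succeq0$ have unit diagonal, let $\max_iq_i\le q$, and suppose*
$$q\|G\|_2\le(\log p)^{-8},\qquad q\,\Delta(G)^2\le p^{-a}.$$
*Define $J_{ij}=G_{ij}\mathbf 1\{|G_{ij}|\le(\log p)^{-5}\}$. There is a family $\mathcal S$ of prior probability at least $1-p^{-A'}$ with the following property. If $U=S\cup S'$ with $S,S'\in\mathcal S$, then every component of the subgraph of $\Gamma(G)$ induced on $U$ has at most $m$ vertices, and*
$$\|J_{U,U}\|_2\le C(a,A')\,(\log p)^{-3/2}.$$

**Theorem 2.4.** *Fix $a>0$ and $C_{\min}\in(0,1]$. There are constants $m=m(a,A)$ and $C=C(a,A,C_{\min})$ such that the following holds. Let $\widehat\Sigma_{ii}=1$ and $q_i\le q$ for all $i$, and assume that*

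*(i) $q\|\widehat\Sigma\|_2\le(\log p)^{-8}$;*

*(ii) $q\,\Delta(\widehat\Sigma)^2\le p^{-a}$;*

*(iii) $\widehat\Sigma_{B,B}\succeq C_{\min}I$ whenever $|B|\le m$.*

*Then the sampler succeeds within $p^C$ steps.*

These three statements are proved in Section 5. Since $m$ is constant, conditions (i)–(iii) can be checked in polynomial time. For a tight frame, $\|\widehat\Sigma\|_2=p/n$, and (i) reads $n\ge s_0\log^8p$ with $s_0=pq$. If the coherence is at most $(\log p)^{-5}$, then (ii) holds, and so does (iii) with $C_{\min}=1/2$. The theorem therefore covers explicit designs with sparsity far above $\sqrt n$. It imposes no restricted eigenvalue condition of order $s_0$.

### 2.3 Fixed coefficient vectors

Now let $\theta_0$ be deterministic, as in [JM13], so that the prior serves only to define (2). We take $n\le p$ and
$$\nu_i=(1-q)\,\delta_0+q\,\mathrm{Cauchy}(\tau),\qquad q=s_0/p,\quad1\le s_0\le p/2,\quad p^{-a}\le\tau/\sigma\le p^a,\tag{7}$$
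where $\tau$ is the scale and $a\ge1$ is fixed. Let $\Theta$ be the set of vectors with $\|\theta_0\|_0\le s_0$ and $\|\theta_0\|_\infty\le p^a\sigma$.

**Theorem 2.5.** *There are $C,c>0$, depending only on $a$ and $A$, such that the following holds. Assume (7), $\widehat\Sigma_{ii}=1$ for all $i$, and $\mathrm{RIP}(Cs_0\log p,\,c/\log p)$. Then the sampler, run for at most $p^6$ steps, satisfies*
$$\sup_{\theta_0\in\Theta}\mathbb E_W\,d_{\rm TV}(\widehat\mu,\mu_{Y,\sigma})\le p^{-A}.$$

For fixed $\theta_0$, the isometry constant has to tend to zero.

**Proposition 2.6.** *There is an absolute constant $C$ with the following property. Let $\varepsilon=C/\sqrt{\log p}$. Suppose a randomized polynomial-time algorithm has expected total variation error at most $1/2$ for every prior (7), every $\theta_0\in\Theta$, and every design with $\widehat\Sigma_{ii}=1$ and $\|\widehat\Sigma-I\|_2\le\varepsilon$. Then $\mathsf{NP}\subseteq\mathsf{BPP}$.*

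The proofs are in Section 6 and Appendix B. In particular, unless $\mathsf{NP}\subseteq\mathsf{BPP}$, the random support in Theorem 2.4 cannot be replaced by an arbitrary one.

## 3 Random Gaussian designs

Let the rows of $\mathbf X$ be i.i.d. $\mathsf N(0,\Sigma)$, independent of $\theta_0\sim\nu$ and of $W$. Expectations now include the design. The algorithm does not use $\Sigma$.

**Theorem 3.1.** *Fix $a>0$ and $C_{\min}\in(0,1]$. There are constants $m=m(a,A)$ and $C=C(a,A,C_{\min})$ such that the following holds. Let $\Sigma_{ii}=1$ and $q_i\le s_0/p$ for all $i$, and assume that*

*(i) $s_0\|\Sigma\|_2^2\le p^{1-a}$;*

*(ii) $\Sigma_{B,B}\succeq C_{\min}I$ whenever $|B|\le m$.*

*If*
$$n\ge C\,(s_0+\log p)\log^3p,$$
*then the sampler succeeds within $p^C$ steps.*

The assumptions hold for every correlation matrix with bounded condition number when $s_0\le p^{1-2a}$. They also allow $\Sigma$ to be singular or to have polynomially large eigenvalues.

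We next state the consequence for model selection. Run the sampler independently $p^{2A+4}$ times. Let $\widehat S_1$ be the support that occurs most often, and let $\widehat S_2$ be the set of indices that occur in more than half of the supports.

**Theorem 3.2.** *Assume the hypotheses of Corollary 2.2, Theorem 2.4 or Theorem 3.1, with $A+2$ in place of $A$. Then every selector $\widetilde S=\widetilde S(\mathbf X,Y)$, whatever its computational cost, satisfies*
$$\mathbb P(\widehat S_1=S)\ge\mathbb P(\widetilde S=S)-p^{-A},\qquad\mathbb E|\widehat S_2\triangle S|\le\mathbb E|\widetilde S\triangle S|+p^{-A}.$$

Both theorems are proved in Section 5.

**Remark 3.3 (Sample size).** For $\Sigma=I$, binary coefficients and small noise, recovery is statistically possible with $o(s_0\log(p/s_0))$ samples. Unless the noise is exponentially small, efficient recovery is conjectured to need order $s_0\log(p/s_0)$ samples; see [GZ22, BEH+22] for evidence. If so, then for $s_0$ a fixed power of $p$, the sample size in Theorem 3.1 is within a factor $O(\log^2p)$ of the smallest at which Theorem 3.2 can hold.

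## 4 Proof of Theorem 2.1

### 4.1 Weakly coupled blocks

**Lemma 4.1.** *Let a finite set $U$ be partitioned into blocks. Let $\Omega=\prod_{i\in U}\{-a_i,a_i\}$, where $\|a_B\|_2\le R$ for every block $B$. Let $D$ and $J$ be symmetric, with $D$ block diagonal, $\|J\|_2\le\varepsilon$ and $\varepsilon R^2\le1/2$. Define a law on $\Omega$ by*
$$\rho_h(V)\propto\exp\big\{-\tfrac14\langle V,(D+J)V\rangle+\langle h,V\rangle\big\}.$$
*Then, for all $h,u\in\mathbb R^U$ and $F:\Omega\to\mathbb R$,*

*(a) $\operatorname{Var}_{\rho_h}(F)\le2\sum_B\mathbb E_{\rho_h}\operatorname{Var}_{\rho_h}(F\mid V_{B^c})$;*

*(b) $\mathbb E_{\rho_0}e^{\langle u,V\rangle}\le e^{R^2\|u\|_2^2}$.*

The proof is in Appendix A.

### 4.2 A weak Poincaré inequality

The next proposition is the main step. It holds for every response vector and every product prior.

**Proposition 4.2.** *Let $\widehat\Sigma_{ii}\le2$, and let $\mathcal S$ be a family whose pairwise unions are $(m,C_{\min},\varepsilon)$-regular. Let $b\ge1$ and $R=8b\sqrt m/C_{\min}$, and assume $\varepsilon R^2\le1/2$. Put $\mu=\mu_{y,\sigma}$ and*
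$$\mathcal G=\big\{\theta:\ \operatorname{supp}(\theta)\in\mathcal S,\ \ \|\mathbf X^{\mathsf T}(y-\mathbf X\theta)\|_\infty\le b\sigma\sqrt n\big\}.$$
*Then every measurable $f:\mathbb R^p\to[0,1]$ satisfies*
$$\operatorname{Var}_\mu(f)\le4e^{(m-1)R^2}\sum_{i=1}^p\mathbb E_\mu\operatorname{Var}_\mu(f\mid\theta_{-i})+\mu(\mathcal G^c)+e^{-b^2}.\tag{8}$$

*Proof.* **Step 1: exchanging coordinates.** Let $\theta,\theta'$ be independent with law $\mu$. Put
$$V=\frac{\sqrt n}{\sigma}(\theta-\theta'),\qquad U=\operatorname{supp}(V).$$
Let $\mathcal O$ be the list of unordered pairs $\{\theta_i,\theta_i'\}$, $i\in[p]$. It determines $U$, the magnitudes $|V_i|$, and the midpoint $\bar\theta=(\theta+\theta')/2$.

The measure $\nu\otimes\nu$ is invariant under exchanging $\theta_i$ with $\theta_i'$, for each $i$. Under this measure, the signs of $V_U$ are therefore uniform given $\mathcal O$. Moreover,
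$$\frac{\|y-\mathbf X\theta\|_2^2+\|y-\mathbf X\theta'\|_2^2}{2\sigma^2}=\frac{\|y-\mathbf X\bar\theta\|_2^2}{\sigma^2}+\frac14\langle V,\widehat\Sigma V\rangle .$$
Under $\mu\otimes\mu$, the conditional law on the $2^{|U|}$ choices of signs is thus
$$\mathbb P(V\mid\mathcal O)\propto\exp\{-\tfrac14\langle V,\widehat\Sigma V\rangle\}.\tag{9}$$

Fix a partition and a matrix $D$ for every regular set. Call $\mathcal O$ *good* if $U$ is regular and $\|V_B\|_2\le R$ for each of its blocks.

**Step 2: $\mathcal O$ is usually good.** We claim that
$$\mathbb P(\mathcal O\text{ is not good})\le2\mu(\mathcal G^c)+e^{-b^2}.\tag{10}$$
If $\theta,\theta'\in\mathcal G$, then $U$ is regular and $\|\widehat\Sigma V\|_\infty\le2b$. So fix $\mathcal O$ for which $U$ is regular but some block has norm greater than $R$. It suffices to show that $\|\widehat\Sigma V\|_\infty\le2b$ has conditional probability at most $e^{-b^2}$.

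Let $U_1$ be the union of the blocks with norm greater than $R$, and let $U_0=U\setminus U_1$. Condition also on $V_{U_1}$, and set
$$v=\|V_{U_1}\|_2>R,\qquad u=-\widehat\Sigma_{U_0,U_1}V_{U_1}.$$
Since $D_{U_0,U_1}=0$, we have $\|u\|_2\le\varepsilon v$. If $\|\widehat\Sigma V\|_\infty\le2b$, then
$$\langle V_{U_1},(\widehat\Sigma V)_{U_1}\rangle\le2b\sqrt m\sum_{B\subseteq U_1}\|V_B\|_2\le\frac{2b\sqrt m}{R}\,v^2=\frac{C_{\min}}4v^2 .$$
The left side is at least $(C_{\min}-\varepsilon)v^2-\langle u,V_{U_0}\rangle$. The assumption $\varepsilon R^2\le1/2$ gives $\varepsilon\le C_{\min}/4$. Hence
$$\langle u,V_{U_0}\rangle\ge C_{\min}v^2/2.\tag{11}$$

By (9), the conditional law of $V_{U_0}$ is proportional to $\rho_0(V_{U_0})\,e^{\langle u,V_{U_0}\rangle/2}$, with $\rho_0$ as in Lemma 4.1 on $U_0$. The normalizing constant is at least $1$, because $\rho_0$ is symmetric. By Lemma 4.1(b), the conditional probability of (11) is at most
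$$e^{-C_{\min}v^2/4}\,\mathbb E_{\rho_0}e^{\langle u,V_{U_0}\rangle}\le\exp\Big\{-\Big(\frac{C_{\min}}4-\varepsilon^2R^2\Big)v^2\Big\}\le e^{-C_{\min}R^2/8}\le e^{-b^2}.$$
Here we used $\varepsilon^2R^2\le\varepsilon/2\le C_{\min}/8$. This proves (10).

**Step 3: transferring the inequality.** Given $\mathcal O$, the variables $f(\theta)$ and $f(\theta')$ have the same law. Therefore
$$\operatorname{Var}_\mu(f)=\tfrac12\mathbb E(f(\theta)-f(\theta'))^2\le\tfrac12\mathbb P(\mathcal O\text{ is not good})+2\,\mathbb E\big[\mathbf 1_{\rm good}\operatorname{Var}(f(\theta)\mid\mathcal O)\big].\tag{12}$$

Fix a good $\mathcal O$, and regard $f(\theta)$ as a function $F(V)$. Lemma 4.1(a) bounds its variance by twice the sum of the expected block variances.

Given $V_{B^c}$, the law of $V_B$ is a product measure reweighted by $\exp\{-\frac14\sum_{i\ne j\in B}\widehat\Sigma_{ij}V_iV_j\}$. Since $|\widehat\Sigma_{ij}|\le2$, the ratio of the largest weight to the smallest is at most $e^{(m-1)R^2}$. The product measure satisfies the Efron–Stein inequality. Both variances and expected conditional variances are minima of mean squared errors, so reweighting costs at most this ratio. We obtain
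$$\operatorname{Var}(F\mid\mathcal O)\le2e^{(m-1)R^2}\sum_{i=1}^p\mathbb E\big[\operatorname{Var}(F\mid\mathcal O,V_{-i})\,\big|\,\mathcal O\big].\tag{13}$$

Finally, $(\mathcal O,V_{-i})$ determines $\theta_{-i}$. Hence
$$\mathbb E\operatorname{Var}(f(\theta)\mid\mathcal O,V_{-i})\le\mathbb E\operatorname{Var}(f(\theta)\mid\theta_{-i}).$$
Combining this with (10), (12) and (13) proves (8). ∎

### 4.3 Annealing

Fix $Y^0,\dots,Y^K$ and a number $M\ge1$. Write $r_t(\theta)=(Y^t-\mathbf X\theta)/\sigma_t$, and define
$$\beta_t=1-\mu_t\big\{\operatorname{supp}(\theta)\in\mathcal S,\ \ \|\mathbf X^{\mathsf T}r_t(\theta)\|_\infty\le b\sqrt n,\ \ \|r_t(\theta)\|_2\le M\big\}.\tag{14}$$

**Lemma 4.3.** *Under the assumptions of Proposition 4.2, let $\gamma=(4M)^{-4}$ and $T\ge4pe^{(m-1)R^2}\log(1/\delta)$. Given $Y^0,\dots,Y^K$, the total variation distance between the output law and $\mu_K$ is at most*
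$$d_{\rm TV}(\nu,\mu_0)+\sum_{t=1}^K\Big(2\sqrt{\delta+\beta_t+e^{-b^2}}+\beta_{t-1}+\mathbf 1\{\|g^t\|_2>M\}\Big).\tag{15}$$

*Proof.* Let $P$ be one Gibbs step for $\mu_t$. Markov kernels contract total variation, so it suffices to bound $d_{\rm TV}(\mu_{t-1}P^T,\mu_t)$ by the $t$-th summand. We may assume $\|g^t\|_2\le M$ and $\beta_t\le1/2$, since otherwise that summand is at least $1$.

Let $E=\{\theta:\min(\|r_{t-1}\|_2,\|r_t\|_2)\le M\}$. We have $r_{t-1}=(r_t+\sqrt\gamma g^t)/\sqrt{1+\gamma}$. On $E$ this gives $\|r_t\|_2\le2M$ and
$$\big|\,\|r_{t-1}\|_2^2-\|r_t\|_2^2\,\big|\le4\sqrt\gamma M^2+4\gamma M^2\le\tfrac12 .$$
The normalizing constants $Z_t=\int e^{-\|r_t\|_2^2/2}d\nu$ therefore satisfy $Z_{t-1}\ge e^{-1/4}Z_t\,\mu_t(E)$. Hence the density $f=d\mu_{t-1}/d\mu_t$ is at most $2e^{1/2}<4$ on $E$. Put $h=\min(f,4)/4$. Then $\|f-4h\|_{L^1(\mu_t)}\le\mu_{t-1}(E^c)\le\beta_{t-1}$.

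The operator $P$ is an average of orthogonal projections in $L^2(\mu_t)$. It preserves the class of $[0,1]$-valued functions, and
$$\operatorname{Var}(Ph)\le\operatorname{Var}(h)-\frac1p\sum_i\mathbb E\operatorname{Var}(h\mid\theta_{-i}).$$
Let $\beta'=\beta_t+e^{-b^2}$. By (8),
$$\operatorname{Var}(Ph)-\beta'\le\Big(1-\frac{e^{-(m-1)R^2}}{4p}\Big)\big(\operatorname{Var}(h)-\beta'\big).$$
Iterating gives $\operatorname{Var}(P^Th)\le\delta+\beta'$. By reversibility,
$$d_{\rm TV}(\mu_{t-1}P^T,\mu_t)=\tfrac12\|P^Tf-1\|_{L^1(\mu_t)}\le2\sqrt{\delta+\beta'}+\beta_{t-1}.\qquad∎$$

### 4.4 Summary: proof of Theorem 2.1

Take $b=2\sqrt{\log(2p/\delta)}$. Assumption (i) then gives $\varepsilon R^2\le1/2$, and $e^{(m-1)R^2}=\Lambda$.

For each $t$, $r_t(\theta_0)$ is standard Gaussian and independent of $\theta_0$. Thus $\mu_t$ is the conditional law of $\theta_0$ given $Y^t$. It follows that $\mathbb E\beta_t$ is the probability that $\theta_0$ itself violates a requirement in (14). By PIC and Gaussian tail bounds,
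$$\mathbb E\beta_t\le\delta+2pe^{-b^2/4}+\delta=3\delta.$$
Also $\mathbb P(\|g^t\|_2>M)\le\delta$. Each summand of (15) therefore has expectation at most $2\sqrt{5\delta}+4\delta\le9\sqrt\delta$.

Our choice of $K$ gives $\sigma_0\ge\sigma e^{\gamma K/4}\ge\sigma e^L/\delta$. The quantity $\mathbb E\,d_{\rm TV}(\nu,\mu_0)$ is the distance between the joint law of $(\theta_0,Y^0)$ and the product of its marginals. By convexity, with $\theta,\theta'$ independent of law $\nu$,
$$\mathbb E\,d_{\rm TV}(\nu,\mu_0)\le\mathbb E\min\Big(1,\frac{\|\mathbf X(\theta-\theta')\|_2}{2\sigma_0}\Big)\le3\delta.\tag{16}$$
Averaging the output law over the added noise cannot increase its distance from $\mu_K=\mu_{Y,\sigma}$. The expected error is thus at most $3\delta+9K\sqrt\delta\le12K\sqrt\delta$. ∎

## 5 Proof of Theorems 2.4, 3.1 and 3.2

### 5.1 Proof of Lemma 2.3

Constants in this proof depend only on $a$ and $A'$. Write $\Gamma=\Gamma(G)$, $\Delta=\Delta(G)$, and
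$$\eta^2=3(\log p)^{-8},\qquad\omega=\eta\sqrt{2\log p}.$$
We use repeatedly that $\sum_iG_{ji}^2=(G^2)_{jj}\le\|G\|_2$. For $z\in\mathbb Z^p$, put $\mathcal C(z)=\{j:|(Jz)_j|>2\omega\}$.

**The family.** Let $\mathcal S$ consist of the sets $S$ with the following properties.

- (S1) Every connected set of $m+1$ vertices of $\Gamma$ contains fewer than $m/2$ elements of $S$.
- (S2) $\sum_{i\in S}J_{ji}^2\le\eta^2$ for every $j\in[p]$.
- (S3) $|S\cap\mathcal C(z)|\le2q|\mathcal C(z)|+(A'+4)\|z\|_1\log p$ for every $z\in\mathbb Z^p$.

Counting spanning trees shows that there are at most $p(4\Delta)^m$ connected sets of size $m+1$. So (S1) fails with probability at most $2p(8\Delta\sqrt q)^m\le p^{-A'-1}$.

For (S2), apply (4) to the variables $(\log p)^{10}J_{ji}^2\mathbf 1\{i\in S\}$ with $x=(A'+2)\log p$. A union bound over $j$ gives failure probability at most $p^{-A'-1}$.

For (S3), note that $\mathcal C(0)$ is empty and that at most $(2p)^N$ integer vectors have $\|z\|_1=N$. By (4), the failure probability is at most $\sum_{N\ge1}(2p)^Np^{-(A'+4)N}\le p^{-A'-1}$.

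Thus $\mathcal S$ has probability at least $1-p^{-A'}$. The rest of the proof applies to arbitrary $S,S'\in\mathcal S$ and any $U\subseteq S\cup S'$.

By (S1), every component of $U$ has at most $m$ vertices, and every $j\in[p]$ has fewer than $m$ neighbors in $U$. By (S2), $\|J_{j,U}\|_2^2\le2\eta^2$ for every $j$. Put $\lambda=\|J_{U,U}\|_2$. We first assume $\lambda\le2$.

**A counting bound.** Let $x$ be supported on $U$. Each row of $G-J$ has at most $m$ nonzero entries in $U$, all of magnitude at most $1$. Hence
$$\|(G-J)x\|_2^2\le m\|G\|_2\|x\|_2^2,\qquad\|Gx\|_2^2\le\|G\|_2\langle x,Gx\rangle\le(m+2)\|G\|_2\|x\|_2^2 .$$
In particular, $\|Jx\|_2^2\le C\|G\|_2\|x\|_2^2$.

Round the coordinates of $x$ independently to adjacent integers, without bias, and call the result $z$. Then $\mathbb E\|z\|_1=\|x\|_1$. Hoeffding's inequality gives
$$\mathbb P\{|(J(z-x))_j|>\omega\}\le2e^{-\omega^2/\eta^2}=2p^{-2}.$$
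Some $z$ therefore satisfies both $\|z\|_1\le2\|x\|_1$ and $\|J(z-x)\|_\infty\le\omega$. For this $z$,
$$\{j:|(Jx)_j|>3\omega\}\subseteq\mathcal C(z),\qquad|\mathcal C(z)|\le\|Jx\|_2^2/\omega^2 .$$
Apply (S3) to $S$ and $S'$, and use $q\|G\|_2/\omega^2\le1/(6\log p)$. This yields
$$\big|\{j\in U:|(Jx)_j|>3\omega\}\big|\le C\Big(\frac{\|x\|_2^2}{\log p}+\|x\|_1\log p\Big).\tag{17}$$

**The operator norm.** Take a unit vector $u$ supported on $U$ with $|\langle u,Ju\rangle|=\lambda$. For $0\le l<\lceil\log_2p\rceil$, let $u^l$ keep the entries of $u$ with magnitude in $(2^{-l-1},2^{-l}]$. Put
$$\bar u=\sum_lu^l,\qquad w^l=u^l+2\sum_{l'<l}u^{l'}.$$
Since $\|u-\bar u\|_2\le p^{-1/2}$,
$$\lambda/2\le|\langle\bar u,J\bar u\rangle|\le\sum_l|\langle u^l,Jw^l\rangle|.\tag{18}$$
The definitions give
$$\|w^l\|_2\le2,\qquad\sum_l2^{-l}\|u^l\|_1\le2,\qquad\sum_l2^{-l}\|w^l\|_1\le8 .$$

For $\zeta\in(0,1)$, let $E_l=\{j\in U:|(Jw^l)_j|>3\omega2^{-l}/\zeta\}$. Apply (17) to $x=\zeta2^lw^l$ and sum over $l$ to get $\sum_l4^{-l}|E_l|\le C\zeta\log p$. By Cauchy–Schwarz,
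$$\sum_l2^{-l}|E_l|^{1/2}\le C\sqrt\zeta\,\log p .$$
Split each inner product in (18) between $U\setminus E_l$ and $E_l$. Since $\|(Jw^l)_U\|_2\le2\lambda$,
$$|\langle u^l,Jw^l\rangle|\le\frac{3\omega}\zeta\,2^{-l}\|u^l\|_1+2\lambda\,2^{-l}|E_l|^{1/2}.$$
Consequently $\lambda/2\le6\omega/\zeta+C\lambda\sqrt\zeta\log p$. Choose $\zeta=c/\log^2p$ so that the last term is at most $\lambda/4$. Then
$$\lambda\le24\omega/\zeta\le C(\log p)^{-3/2}.\tag{19}$$

It remains to remove the assumption $\lambda\le2$. Adding one index to $U$ increases $\lambda$ by at most $\sqrt2\eta\le1$. If the norm on $S\cup S'$ exceeded $1$, some subset would have norm in $(1,2]$, contradicting (19). ∎

### 5.2 Proof of Corollary 2.2 and Theorem 2.4

Take $\delta=p^{-2A-12}$. By (6), assumption (ii) of Theorem 2.1 holds with $L=2p$. Then $K=O(p^3)$ and $12K\sqrt\delta\le p^{-A}/2$. For constant $m$ and $C_{\min}$, $T$ is polynomial in $p$. It remains to verify PIC with $\varepsilon\le c/\log p$, for a small constant $c=c(A,m,C_{\min})$.

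For Corollary 2.2, take $\mathcal S=\{S:|S|\le2s_0+\log(1/\delta)\}$ and $D=I$, and use (4). In this case $m=1$ and $T=O(p\log p)$.

For Theorem 2.4, apply Lemma 2.3 to $G=\widehat\Sigma$ with $A'=2A+13$. For $U=S\cup S'$, take $D=(G-J)_{U,U}$. This matrix is block diagonal along the components of $U$. By (iii), each block is at least $(C_{\min}-\|J_{U,U}\|_2)I\succeq(C_{\min}/2)I$. Thus $\mathrm{PIC}(m,C_{\min}/2,C(\log p)^{-3/2},\delta)$ holds. ∎

### 5.3 Proof of Theorem 3.1

Put $q=s_0/p$, and keep $\delta$ and $A'$ as in Section 5.2. Since $\Delta(\Sigma)\le\|\Sigma\|_2(\log p)^{10}$, assumption (i) implies the hypotheses of Lemma 2.3 for $G=\Sigma$, with $a/2$ in place of $a$.

Remove from the resulting family all sets larger than $s=\lceil2s_0+A'\log p\rceil$. By (4), the remaining family has probability at least $1-\delta$. As in Section 5.2, each pairwise union $U$ has a block diagonal $D\succeq(C_{\min}/2)I$ with
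$$\|\Sigma_{U,U}-D\|_2\le C(\log p)^{-3/2},\qquad\|\Sigma_{U,U}\|_2\le m+1 .$$

We use the following consequence of the Gaussian singular value bounds [DS01]. For fixed $U$, $t>0$ and $x=\sqrt{|U|/n}+t$,
$$\mathbb P\big\{\|\widehat\Sigma_{U,U}-\Sigma_{U,U}\|_2>(2x+x^2)\|\Sigma_{U,U}\|_2\big\}\le2e^{-nt^2/2}.$$
Take a union bound over all $U$ with $|U|\le2s$. Outside an event of probability $p^{-A}/2$, all these sets satisfy
$$\|\widehat\Sigma_{U,U}-\Sigma_{U,U}\|_2\le C'\|\Sigma_{U,U}\|_2\sqrt{\frac{s\log p}n}.$$
If the constant in the sample size is large enough, this gives $\widehat\Sigma_{ii}\le2$ and $\mathrm{PIC}(m,C_{\min}/2,c/\log p,\delta)$. Now apply Theorem 2.1 conditionally on $\mathbf X$. ∎

### 5.4 Proof of Theorem 3.2

Condition on $(\mathbf X,Y)$. Let $d=d_{\rm TV}(\widehat\mu,\mu_{Y,\sigma})$ and $N=p^{2A+4}$.

The vector of empirical support frequencies has expected $\ell_2$ distance at most $N^{-1/2}$ from its mean. Hence the posterior probability of $\widehat S_1$ is, in expectation, within $2(d+N^{-1/2})$ of the largest posterior probability of a support. No selector has conditional success probability above that maximum.

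Let $\pi_i$ be the posterior probability that $i\in S$, and let $\widehat\pi_i$ be the empirical frequency. The smallest conditional Hamming risk is $\sum_i\min(\pi_i,1-\pi_i)$. The risk of $\widehat S_2$ exceeds it by at most $2\sum_i|\widehat\pi_i-\pi_i|$, whose expectation is at most $2p(d+N^{-1/2})$.

Both claims follow from $\mathbb E\,d\le p^{-A-2}$. ∎

## 6 Proof of Theorem 2.5

Constants here depend only on $a$ and $A$. Take $\delta=p^{-2A-12}$ and $M=2p$. Choose $L=C\log p$ so that $\|\mathbf X\theta\|_2\le\sigma e^L$ holds on $\Theta$, and also with $\nu$-probability at least $1-\delta$. Define $\gamma,K,T$ by (5) with $\Lambda=1$. Then $K\le p^5$, $KT\le p^6$ and $\sigma_0\le p^C\sigma$.

We bound the expectation of (15). The law of $Y^0$ is within $2\delta$ of its law under $\theta_0\sim\nu$. So (16) gives $\mathbb E\,d_{\rm TV}(\nu,\mu_0)\le5\delta$.

Fix $t$ and write $Y^t=\mathbf X\theta_0+\sigma_tg$, with $g$ standard Gaussian. We work on the event $\|g\|_2\le p$, which has probability at least $1-\delta$. The measure $\mu_t$ is proportional to $\ell(\theta)\nu(d\theta)$, where
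$$\ell(\theta)=\exp\{(\|g\|_2^2-\|r_t(\theta)\|_2^2)/2\},\qquad\mathbb E\,\ell(\theta)=1 .$$

Consider the vectors that vanish outside $\operatorname{supp}(\theta_0)$ and satisfy $\|\theta-\theta_0\|_\infty\le\sigma p^{-3}$. By (7), they have prior mass at least $p^{-Cs_0}$. Each satisfies $\|\mathbf X(\theta-\theta_0)\|_2\le\sigma/p$, and hence $\ell(\theta)\ge e^{-2}$. Therefore
$$\int\ell\,d\nu\ge p^{-C_1s_0}.\tag{20}$$
We now check the three requirements in (14), with $\mathcal S=\{S:|S|\le s\}$ and $s=C_2s_0\log p$.

*Support size.* By (20), $\mathbb E\,\ell=1$ and (4), the expected posterior mass of $\{\|\theta\|_0>s\}$ on our event is at most $p^{C_1s_0}e^{2s_0-s}$. This is at most $\delta$ when $C_2$ is large.

*Residual norm.* If $\|r_t(\theta)\|_2>2p$, then $\ell(\theta)\le e^{-3p^2/2}$. By (20), such vectors have posterior mass at most $\delta$.

*Residual correlations.* Suppose $\|\theta\|_0\le s$ and $\|r_t(\theta)\|_2\le2p$. Restricted isometry of order $2s$ gives $\|\theta-\theta_0\|_2\le6p\sigma_t$. Hence the numbers $z_i$ in (3) satisfy $|z_i|\le p^C\sigma$.

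Whenever $|z_i|\le p^C\sigma$, the interval $z_i\pm\sigma_t/\sqrt n$ has $\nu_i$-mass at least $p^{-C_3}$. Since $\langle x_i,r_t(\theta)\rangle=n(z_i-\theta_i)/\sigma_t$, formula (3) then gives
$$\mu_t\big\{|\langle x_i,r_t(\theta)\rangle|>b\sqrt n\ \big|\ \theta_{-i}\big\}\le p^{C_3}e^{(1-b^2)/2}\le\delta/p$$
for $b=C_4\sqrt{\log p}$ with $C_4$ large. Sum this bound over $i$.

Together these estimates give $\mathbb E\beta_t\le4\delta$. Proposition 4.2 applies with $m=C_{\min}=1$ once the isometry constant $\varepsilon$ of order $2s$ satisfies $64\varepsilon b^2\le1/2$. By Lemma 4.3, the expected error is $O(K\sqrt\delta)$, which is at most $p^{-A}$. ∎

## Appendix A. Proof of Lemma 4.1

Put $Q=(\varepsilon I-J)/2$, so that $0\preceq Q\preceq\varepsilon I$. Since $\|V\|_2$ is constant on $\Omega$,
$$\rho_h(V)\propto\exp\{-\tfrac14\langle V,DV\rangle+\tfrac12\langle V,QV\rangle+\langle h,V\rangle\}.$$
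Let $Z=Q^{1/2}V+g$, with $g$ an independent standard Gaussian vector. The joint density of $(V,Z)$ is proportional to
$$\exp\{-\tfrac14\langle V,DV\rangle+\langle h+Q^{1/2}Z,V\rangle-\tfrac12\|Z\|_2^2\}.$$
Given $Z$, the blocks are independent, and so $\operatorname{Cov}(V\mid Z)\preceq R^2I$.

The density of $Z$ is $e^{-\Psi}$, where
$$\nabla^2\Psi=I-Q^{1/2}\operatorname{Cov}(V\mid Z)\,Q^{1/2}\succeq\tfrac12I .$$
For such a density, the Brascamp–Lieb inequality [BL76] gives $\operatorname{Var}\phi(Z)\le2\,\mathbb E\|\nabla\phi(Z)\|_2^2$. Take $\phi(Z)=\mathbb E[F\mid Z]$. Then $\nabla\phi=Q^{1/2}\operatorname{Cov}(V,F\mid Z)$, so $\|\nabla\phi\|_2^2\le\varepsilon R^2\operatorname{Var}(F\mid Z)$. It follows that
$$\operatorname{Var}(F)\le2\,\mathbb E\operatorname{Var}(F\mid Z)\le2\sum_B\mathbb E\operatorname{Var}(F\mid Z,V_{B^c})\le2\sum_B\mathbb E\operatorname{Var}(F\mid V_{B^c}).$$
The middle step is the Efron–Stein inequality. This proves (a).

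For (b), let $\psi(t)=\log\mathbb E_{\rho_0}e^{t\langle u,V\rangle}$. Symmetry gives $\psi(0)=\psi'(0)=0$. By (a), $\psi''(t)=\operatorname{Var}_{\rho_{tu}}\langle u,V\rangle\le2R^2\|u\|_2^2$. Hence $\psi(1)\le R^2\|u\|_2^2$. ∎

## Appendix B. Proof of Proposition 2.6

For some $c_0>0$, it is NP-hard to find an independent set of at least $1-c_0$ times the maximum size in a graph of maximum degree three [AK00]. Take such a graph on $s_0$ vertices, with adjacency matrix $H$ and independence number $\alpha\ge s_0/4$.

Set $n=p=s_0^2$, $\sigma=\sqrt n$, $\tau=1$ and $\beta=\varepsilon/3$. For large $s_0$ we have $\varepsilon\le1/3$. Let $G=I+\beta H$, and choose $\mathbf X=\sqrt n\,(G\oplus I)^{1/2}$. Then $\widehat\Sigma=G\oplus I$ has unit diagonal and $\|\widehat\Sigma-I\|_2\le\varepsilon$. Put
$$\theta_0=(z\,G^{-1}\mathbf 1,\,0)\in\Theta,\qquad z=\sqrt{(1+\beta)\log p}.$$
The data can be generated in polynomial time to any polynomial number of bits.

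Under the posterior, the first $s_0$ coordinates are independent of the rest. Their density with respect to the prior is proportional to $\exp\{\langle h,\theta\rangle-\frac12\langle\theta,G\theta\rangle\}$, where $h=z\mathbf 1+\xi$ and $\xi\sim\mathsf N(0,G)$. With probability $1-o(1)$ we have $\|\xi\|_2\le2\sqrt{s_0}$, which we now assume.

The posterior weight of a support $U\subseteq[s_0]$ is
$$w(U)=\Big(\frac{q\sqrt{2\pi}}{1-q}\Big)^{|U|}\,\frac{e^{\langle h_U,G_{U,U}^{-1}h_U\rangle/2}}{\sqrt{\det G_{U,U}}}\ \mathbb E\prod_{i\in U}\frac1{\pi(1+\vartheta_i^2)},$$
where $q=p^{-1/2}$ and $\vartheta\sim\mathsf N(G_{U,U}^{-1}h_U,G_{U,U}^{-1})$. By Jensen's inequality and $\log(1+x^2)\le2|x|$, the logarithm of the last expectation lies between $-O(s_0\sqrt{\log p})$ and $0$. Thus, with absolute implied constants,
$$\log w(U)=\frac{\log p}2\Big((1+\beta)\langle\mathbf 1,G_{U,U}^{-1}\mathbf 1\rangle-|U|\Big)+O\big(s_0\sqrt{\log p}\big).$$

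Let $e(U)$ be the number of edges inside $U$, and let $d=H_{U,U}\mathbf 1$. Then $\|d\|_2^2\le6e(U)$, and
$$\langle\mathbf 1,G_{U,U}^{-1}\mathbf 1\rangle=|U|-2\beta e(U)+\beta^2\langle d,G_{U,U}^{-1}d\rangle\le|U|-\beta e(U),$$
with equality when $U$ is independent. Therefore
$$\log w(U)\le\frac{\beta\log p}2\big(|U|-e(U)\big)+O\big(s_0\sqrt{\log p}\big),$$
and the matching lower bound holds for independent sets.

Compare the total weight of at most $2^{s_0}$ supports with the weight of a maximum independent set. With posterior probability $1-o(1)$,
$$|U|-e(U)\ge\alpha-O\Big(\frac{s_0}{\varepsilon\sqrt{\log p}}\Big)\ge(1-c_0)\alpha,$$
provided the constant $C$ in the proposition is large enough. Deleting one endpoint of each edge of $U$ leaves an independent set of at least this size.

A sampler with expected error at most $1/2$ produces such a set with probability at least $1/2-o(1)$. Repetition then gives $\mathsf{NP}\subseteq\mathsf{BPP}$. ∎

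## References

[AK00] P. Alimonti and V. Kann, Some APX-completeness results for cubic graphs, *Theoret. Comput. Sci.* 237 (2000).

[Atc21] Y. Atchadé, Approximate spectral gaps for Markov chain mixing times in high dimensions, *SIAM J. Math. Data Sci.* 3 (2021).

[BB19] R. Bauerschmidt and T. Bodineau, A very simple proof of the LSI for high temperature spin systems, *J. Funct. Anal.* 276 (2019).

[BEH+22] A. Bandeira, A. El Alaoui, S. Hopkins, T. Schramm, A. Wein and I. Zadik, The Franz–Parisi criterion and computational trade-offs in high dimensional statistics, arXiv:2205.09727.

[BL76] H. Brascamp and E. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

[CLTZ26] Z. Chen, J. Li, K. Tian and Y. Zhu, Separating oblivious and adaptive models of variable selection, arXiv:2602.16568.

[CP09] E. Candès and Y. Plan, Near-ideal model selection by $\ell_1$ minimization, *Ann. Statist.* 37 (2009).

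[CS24] P. Caputo and A. Sinclair, Nonlinear dynamics for the Ising model, *STOC* (2024).

[DS01] K. Davidson and S. Szarek, Local operator theory, random matrices and Banach spaces, *Handbook of the Geometry of Banach Spaces*, vol. 1 (2001).

[EKZ22] R. Eldan, F. Koehler and O. Zeitouni, A spectral condition for spectral gap: fast mixing in high-temperature Ising models, *Probab. Theory Related Fields* 182 (2022).

[FZ19] L. Feng and C.-H. Zhang, Sorted concave penalized regression, *Ann. Statist.* 47 (2019).

[GA25] M. Gao and B. Aragam, Optimality and computational barriers in variable selection under dependence, arXiv:2510.03990.

[GM93] E. George and R. McCulloch, Variable selection via Gibbs sampling, *J. Amer. Statist. Assoc.* 88 (1993).

[GZ22] D. Gamarnik and I. Zadik, Sparse high-dimensional linear regression. Estimating squared error and a phase transition, *Ann. Statist.* 50 (2022).

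[HMRW25] B. Huang, S. Mohanty, A. Rajaraman and D. Wu, Weak Poincaré inequalities, simulated annealing, and sampling from spherical spin glasses, *STOC* (2025).

[HR16] I. Haviv and O. Regev, The restricted isometry property of subsampled Fourier matrices, *SODA* (2016).

[JM13] A. Javanmard and A. Montanari, Model selection for high-dimensional regression under the generalized irrepresentability condition, arXiv:1305.0355.

[JZZ14] J. Jin, C.-H. Zhang and Q. Zhang, Optimality of graphlet screening in high dimensional variable selection, *J. Mach. Learn. Res.* 15 (2014).

[KSTZ25] S. Kumar, P. Sarkar, K. Tian and Y. Zhu, Spike-and-slab posterior sampling in high dimensions, *COLT* (2025).

[KSTZ26] S. Kumar, P. Sarkar, K. Tian and Y. Zhu, High-magnetization sampling at low temperatures: Ising models and Bayesian sparse linear regression, preprint (2026). Cited from memory.

[Leb74] J. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974).

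[LW17] P.-L. Loh and M. Wainwright, Support recovery without incoherence: a case for nonconvex regularization, *Ann. Statist.* 45 (2017).

[MB88] T. Mitchell and J. Beauchamp, Bayesian variable selection in linear regression, *J. Amer. Statist. Assoc.* 83 (1988).

[MB06] N. Meinshausen and P. Bühlmann, High-dimensional graphs and variable selection with the Lasso, *Ann. Statist.* 34 (2006).

[MW24] A. Montanari and Y. Wu, Provably efficient posterior sampling for sparse linear regression via measure decomposition, preprint (2024).

[RV08] M. Rudelson and R. Vershynin, On sparse reconstruction from Fourier and Gaussian measurements, *Comm. Pure Appl. Math.* 61 (2008).

[Wai09] M. Wainwright, Sharp thresholds for high-dimensional and noisy sparsity recovery using $\ell_1$-constrained quadratic programming, *IEEE Trans. Inform. Theory* 55 (2009).

[XGP25] Z. Xun, S. Gupta and E. Price, Posterior sampling by combining diffusion models with annealed Langevin dynamics, *NeurIPS* (2025).

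[YWJ16] Y. Yang, M. Wainwright and M. Jordan, On the computational complexity of high-dimensional Bayesian variable selection, *Ann. Statist.* 44 (2016).

[Zha10] C.-H. Zhang, Nearly unbiased variable selection under minimax concave penalty, *Ann. Statist.* 38 (2010).

[ZY06] P. Zhao and B. Yu, On model selection consistency of Lasso, *J. Mach. Learn. Res.* 7 (2006).
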